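# Continuity of Solutions to Backward and Forward Stochastic Parabolic Equations with Bounded Measurable Coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** Solutions of stochastic parabolic equations in divergence form, with gradient noise and bounded measurable coefficients, are known to be locally bounded. Their continuity, that is, the stochastic De Giorgi–Nash–Moser theorem, has remained open in both directions of time. We settle both questions. For the backward equation the theorem fails, and we find the exact threshold. Bounded solutions are continuous in space if the noise coefficient satisfies a square Dini condition, which is automatic when it is divergence free. For every concave modulus violating this condition there is a discontinuous solution. Both results are obtained from the transposition formulation of the backward equation. For the forward equation no condition on the noise is needed: solutions are almost surely Hölder continuous in time and space, with a deterministic exponent.

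**2020 Mathematics Subject Classification.** Primary 60H15; Secondary 35B65, 35R60, 93E20.

**Key Words.** Backward stochastic parabolic equation, transposition solution, gradient noise, De Giorgi–Nash–Moser theorem, square Dini condition.

## 1 Introduction

Linear parabolic equations with merely measurable coefficients arise whenever a nonlinear equation is linearized along a solution whose regularity is not yet known. In Control Theory they appear in pairs, as a state equation and its adjoint. Continuity of the former gives a meaning to pointwise observations, and continuity of the latter governs the regularity of optimal controls.

### 1.1 Review on deterministic equations

Let $a$ be bounded, measurable and uniformly elliptic. By the theorem of De Giorgi, Nash and Moser [7, 17, 16], weak solutions of
$$
\partial_tu=\operatorname{div}(a\nabla u)\tag{1.1}
$$
are locally Hölder continuous, with an exponent depending only on the dimension and the ellipticity constants. After time reversal, the adjoint of (1.1) is an equation of the same type, so one theorem covers both. This symmetry is lost in the stochastic setting.

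### 1.2 Review on forward stochastic equations

Given independent Brownian motions $W^k$, the counterpart of (1.1) is
$$
du=\big[\operatorname{div}(a\nabla u+F)+f\big]dt+(\sigma^k\cdot\nabla u+g^k)\,dW^k,\tag{1.2}
$$
with summation over $k$. The noise $\sigma^k\cdot\nabla u\,dW^k$ has the same scaling as the leading term, so it is not a perturbation. The closest results that we know are the following.

- When $\sigma=0$, Hölder continuity was proved by Debussche, de Moor and Hofmanová [6] and by Hsu, Wang and Wang [9].
- For bounded measurable $\sigma$, Dareiotis and Gerencsér [4, 5] proved boundedness, a weak Harnack inequality, and almost sure continuity at each prescribed point. The exceptional event depends on the point.
- Agresti, Sauerbrey and Veraar [1] proved Hölder continuity when $\sigma$ is sufficiently smooth in space, by removing the noise with a stochastic flow. They single out Hölder continuity under gradient noise as a key open problem.

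### 1.3 Backward stochastic equations

The adjoint of (1.2) is
$$
-dy=\operatorname{div}\big(a^\top\nabla y-\sigma^kY^k\big)dt-Y^k\,dW^k,\qquad y(T)=G.\tag{1.3}
$$
Its $L^2$ theory is classical [20]. Qiu and Tang [18] obtained global and local $L^\infty$ estimates by De Giorgi's iteration, but not continuity. Schauder theories for backward equations [19, 13] concern Hölder continuous coefficients. The difficulty in (1.3) is that the unknown $Y$, which is only known to be square integrable, stands under a divergence.

**Question (Q):** *Are bounded solutions of (1.2) and (1.3) continuous when $a$ and $\sigma$ are only bounded and measurable?*

Our starting point is the transposition method of Lü and Zhang [14, 15]. In [15] they faced an operator-valued Riccati equation whose martingale term could not be handled directly. They defined its solution by duality with forward test equations and derived its properties from the forward solutions.

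We treat (1.3) in the same way. Formally, $y(t,x)$ is the conditional expectation of $\langle G,u(T)\rangle$, where $u$ starts from $\delta_x$ at time $t$. In contrast to (1.1), the mass $\int u\,dx$ is not conserved. It is a martingale, which receives one increment from each dyadic scale, and continuity of $y$ depends on the square summability of these increments. The same positivity lemma for the test equation that drives this argument, combined with a contraction in $L^p$ for very large $p$, then answers the forward question.

Several ingredients are borrowed. The overlap iteration of Section 4 is Nash's [17]. Lemma 3.3 is a version of Moser's logarithmic estimate [16], and is close in spirit to the weak Harnack inequality of [5]. The role of square summability goes back to Kakutani [10], and a square Dini threshold is known for harmonic measure [8].

Section 2 states the results, and Section 3 collects estimates for the test equation. Sections 4–6 contain the proofs, and Section 7 gives examples.

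## 2 Statement of the main results

Let $(\Omega,\mathcal F,\{\mathcal F_t\},\mathbb P)$ satisfy the usual conditions and carry finitely or countably many independent $\{\mathcal F_t\}$-Brownian motions $W^k$. Write $\mathbb E_t=\mathbb E(\cdot\,|\mathcal F_t)$, and let $\langle\cdot,\cdot\rangle$ be the inner product of $L^2=L^2(\mathbb R^d)$. Quantities indexed by $k$ are measured in $\ell^2$. Integrals without a domain are over $\mathbb R^d$, and $C$ is a generic constant.

**(AS1)** *The coefficients $a$ and $\sigma$ are progressively measurable functions of $(t,\omega,x)$, and there are constants $0<\lambda\le\Lambda$ such that*
$$
|a|\le\Lambda,\qquad|\sigma|\le\Lambda,\qquad a\xi\cdot\xi-\tfrac12\sum_k(\sigma^k\cdot\xi)^2\ge\lambda|\xi|^2\quad(\xi\in\mathbb R^d).
$$

Under (AS1), for square integrable adapted data, (1.2) has a unique solution on $[t,T]$ in
$$
L^2(\Omega;C([t,T];L^2))\cap L^2(\Omega\times(t,T);H^1),
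$$
and it depends continuously on the data [12].

**Definition 2.1.** Let $G\in L^2_{\mathcal F_T}(\Omega;L^2)$. Consider a pair $(y,Y)$, where $y(t)\in L^2_{\mathcal F_t}(\Omega;L^2)$ for each $t$, and $Y$ is adapted and square integrable. It is a *transposition solution* to (1.3) if
$$
\mathbb E\langle G,u(T)\rangle=\mathbb E\langle y(t),\eta\rangle+\mathbb E\int_t^T\langle Y^k,g^k\rangle\,ds\tag{2.1}
$$
for all $t$, all $\eta\in L^2_{\mathcal F_t}(\Omega;L^2)$ and all adapted square integrable $g$. Here $u$ solves (1.2) with $u(t)=\eta$ and $f=0$, $F=0$.

The left side of (2.1) is a bounded linear functional of $(\eta,g)$, so Riesz's theorem gives a unique solution. The $Y$ obtained for $t=0$ serves for every $t$, as one sees by taking $g=0$ on $[0,t)$. By Itô's formula for $\langle y,u\rangle$, any weak solution in the sense of [20] satisfies (2.1). Our results therefore apply to weak solutions.

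**(AS2)** *There is a nondecreasing function $\varpi\ge0$ such that, for a.e. $(t,\omega)$ and all $x_0\in\mathbb R^d$, $r>0$, $\varphi\in C_c^\infty(\mathbb R^d)$,*
$$
\Big|\int\sigma\cdot\nabla\varphi\,dx\Big|\le\varpi(r)\int\Big(1+\frac{|x-x_0|}r\Big)|\nabla\varphi|\,dx,
$$
*and*
$$
\Sigma(\rho):=\Big(\int_0^\rho\varpi(r)^2\,\frac{dr}r\Big)^{1/2}<\infty\qquad(\rho>0).
$$

**Remark 2.1.** The first inequality in (AS2) holds in each of the following cases, and for sums of them.

- If $\operatorname{div}\sigma^k=0$, it holds with $\varpi=0$.
- If $\operatorname{div}\sigma$ is bounded, it holds with $\varpi(r)=Cr$, since $d\int|\varphi|\le\int|x-x_0||\nabla\varphi|$.
- If $\sigma$ has a concave modulus of continuity $\varpi$ in $x$, it holds with this $\varpi$. To see this, subtract $\sigma(x_0)$.

**Theorem 2.1.** *Let (AS1) and (AS2) hold, and let $G$ also be bounded. There are $\alpha\in(0,1)$ and $C$, depending only on $d,\lambda,\Lambda$, with the following property. For each $t<T$, almost surely, $y(t,\cdot)$ has a continuous version, and*
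$$
|y(t,x)-y(t,x')|\le C\|G\|_\infty\Big[\Big(\frac{|x-x'|}\rho\Big)^\alpha+\Sigma(\rho)\Big]\tag{2.2}
$$
*for all $x,x'\in\mathbb R^d$ and $0<\rho\le\sqrt{T-t}$.*

In particular, $y(t,\cdot)$ is Hölder continuous if $\varpi(r)=O(r^\delta)$ for some $\delta>0$. No regularity of $a$ is required. The next result shows that the square Dini condition cannot be weakened, even for the Laplacian.

**Theorem 2.2.** *Let $\varpi:(0,\infty)\to(0,1]$ be concave and nondecreasing, with $\int_0^1\varpi(r)^2r^{-1}dr=\infty$. Let $t_0\in[0,T)$, take $a=I$, and use one Brownian motion. Then there are a deterministic $\sigma$ with*
$$
|\sigma|\le1,\qquad|\sigma(t,x)-\sigma(t,x')|\le2\varpi(|x-x'|),
$$
*an event $\Gamma\in\mathcal F_T$ and a function $\chi\in C_c^\infty(\mathbb R^d)$ with the following property. For $G=1_\Gamma\chi$, with positive probability, no version of $y(t_0,\cdot)$ is continuous at the origin.*

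The forward equation has no such obstruction. Put $H=|f|+|F|+|g|$, and fix $q_1,q_2\in(2,\infty)$ with
$$
\beta:=1-\frac2{q_1}-\frac d{q_2}>0.
$$

**Theorem 2.3.** *Let (AS1) hold, and let $\|H\|_{L^{q_1}(0,T;L^{q_2})}\le K$ almost surely, for a constant $K$. Assume one of the following:*

*(i) $u$ solves (1.2) on $(0,T)\times\mathbb R^d$, and $|u(0)|\le K$;*

*(ii) $u$ is an adapted weak solution of (1.2) on $(0,T)\times B_4$, with paths in $C([0,T];L^2(B_4))\cap L^2(0,T;H^1(B_4))$, and $|u|\le K$.*

*There is $p_0=p_0(d,\lambda,\Lambda,\beta)$ such that, for all $p\ge p_0$ and $\tau\in(0,T)$,*
$$
\mathbb E\|u\|^p_{C^{1/(2p),\,1/p}([\tau,T]\times\overline B_1)}\le CK^p.\tag{2.3}
$$
*The two exponents refer to time and space, and $C$ depends only on $d,\lambda,\Lambda,q_1,q_2,p,\tau,T$.*

**Remark 2.2.** In case (i), suppose only that $\|u(0)\|_\infty$ and the norm of $H$ are almost surely finite. Restrict to the event $\{\|u(0)\|_\infty\le K\}$, switch off the sources when their norm reaches $K$, and let $K\to\infty$. This shows that $u$ is almost surely locally Hölder continuous on $(0,T]\times\mathbb R^d$, with the deterministic spatial exponent $1/p_0$.

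**Remark 2.3.** We do not treat lower order coefficients or regularity up to a lateral boundary. Theorem 2.1 concerns the Cauchy problem only.

## 3 Some preliminary results

Assumption (AS1) is invariant under the scaling $(t,x)\mapsto(s+r^2t,\,x_0+rx)$. This scaling multiplies $F$ and $g$ by $r$, multiplies $f$ by $r^2$, and replaces $\varpi$ by $\varpi(r\,\cdot)$. We may therefore work at unit scale, with initial time $0$.

A *free solution* is the sum of an $\mathcal F_0$-measurable constant and a solution of (1.2) with $H=0$. Estimates conditional on $\mathcal F_0$ are obtained by restricting to events in $\mathcal F_0$. Thus initial values need no integrability in $\omega$.

Let $\gamma(x)=c_d\exp(-\sqrt{1+|x|^2})$ be normalized as a probability density. Put $\gamma_r(x)=r^{-d}\gamma(x/r)$ and $\gamma(S)=\int_S\gamma\,dx$. Then
$$
|\nabla\gamma|\le\gamma,\qquad\gamma_{1/2}\le C\gamma^2\le C\gamma.
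$$
Since $\gamma$ is log-concave, it satisfies Poincaré's inequality [2]:
$$
\int\gamma\,\Big|v-\int\gamma v\Big|^2\le C\int\gamma|\nabla v|^2.
$$

### 3.1 Weighted estimates

We use Itô's formula in the following form (see [11]). If $\Phi\in C^2(\mathbb R)$ has a bounded second derivative, then
$$
\begin{aligned}
d\int\gamma\Phi(u)={}&\int\Big[-\big(\gamma\Phi''\nabla u+\Phi'\nabla\gamma\big)\cdot(a\nabla u+F)+\gamma\Phi'f+\tfrac12\gamma\Phi''|\sigma\cdot\nabla u+g|^2\Big]dx\,dt\\
&+\int\gamma\Phi'\,(\sigma^k\cdot\nabla u+g^k)\,dx\,dW^k.
\end{aligned}\tag{3.1}
$$
When $\Phi(0)=\Phi'(0)=0$, the weight may also be any bounded smooth function with bounded gradient. Local martingales are removed by stopping and Fatou's lemma.

Suppose that $\Phi\ge0$ is convex and $(\Phi')^2\le2\Phi\Phi''$. Put
$$
v=\Phi(u)^{1/2},\qquad Z=\int\gamma v^2,\qquad D=\int\gamma|\nabla v|^2.
$$
Then $2|\nabla v|^2\le\Phi''|\nabla u|^2$. From (3.1), (AS1) and Young's inequality,
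$$
dZ\le\Big(CZ-\lambda D+C\int\gamma\Phi''H^2\Big)dt+dN,\tag{3.2}
$$
where $N$ is a local martingale and $C=C(\lambda,\Lambda)$. If $H=0$, then $d\langle N\rangle\le4\Lambda^2ZD\,dt$.

For $p\ge2$, define $\Phi_n$ by
$$
\Phi_n(0)=\Phi_n'(0)=0,\qquad\Phi_n''(s)=p(p-1)(|s|\wedge n)^{p-2}.
$$
The inequality $(\Phi_n')^2\le2\Phi_n\Phi_n''$ is immediate for $|s|\le n$. It persists for $|s|\ge n$, where the difference of the two sides is constant. Moreover, $\Phi_n\uparrow|s|^p$ and $\Phi_n''\le C_p(1+\Phi_n)$.

**Lemma 3.1.** *There are $\varepsilon>0$ and $C$, depending only on $d,\lambda,\Lambda$, such that every free solution $z$ has the following properties.*

*(a) If $z(0)\ge0$, then $z\ge0$.*

*(b) If $z(0)\in L^1\cap L^2$, then $\mathbb E_0\|z(t)\|_1\le\|z(0)\|_1$.*

*(c) For all $p\ge2$ and $r>0$,*
$$
\mathbb E_0\int\gamma_r|z(t)|^p\le e^{Ct/r^2}\int\gamma_r|z(0)|^p.
$$

*(d) For all $p\ge2$,*
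$$
\mathbb E_0\int_0^1\!\!\int\big(\gamma|z|^p\big)^{1+\varepsilon}dx\,dt\le C\Big(\int\gamma|z(0)|^p\Big)^{1+\varepsilon}.
$$

It is essential that $\varepsilon$ and $C$ do not depend on $p$.

*Proof.* Apply (3.2) and Gronwall's inequality to $\Phi_n$, let $n\to\infty$ and rescale. This gives (c). The choice $\Phi(s)=\Phi_n(s\wedge0)$ with $p=4$ gives (a). For (b), use (3.1) with weight $1$ and $\Phi(s)=\sqrt{s^2+n^{-2}}-n^{-1}$, for which the drift is nonpositive.

For (d), take $\Phi=\Phi_n$ and $\varepsilon=\min\{\lambda/(4\Lambda^2),1/d\}$. By (3.2) and the bound on $\langle N\rangle$, the drift of $Z^{1+\varepsilon}$ is at most
$$
(1+\varepsilon)Z^\varepsilon\big(CZ-\lambda D+2\varepsilon\Lambda^2D\big)\le(1+\varepsilon)Z^\varepsilon\big(CZ-\tfrac\lambda2D\big).
$$
Hence $\mathbb E_0\int_0^1Z^\varepsilon(Z+D)\,dt\le CZ(0)^{1+\varepsilon}$. The Gagliardo–Nirenberg inequality for $\gamma^{1/2}v$ gives
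$$
\int(\gamma v^2)^{1+\varepsilon}\le CZ^{1+\varepsilon-\varepsilon d/2}(Z+D)^{\varepsilon d/2}\le CZ^\varepsilon(Z+D).
$$
Letting $n\to\infty$ finishes the proof. $\square$

Since constants are free solutions, (a) also gives the comparison and maximum principles.

**Lemma 3.2.** *Let $w$ solve (1.2) with $w(0)=0$, and suppose that $\|H\|_{L^{q_1}(0,t_1;L^{q_2})}\le1$ almost surely. Then, for $p\ge2$ and $t\le t_1$,*
$$
\mathbb E\int\gamma|w(t)|^p\le C(d,\lambda,\Lambda,q_1,q_2,p,t_1).
$$

*Proof.* Take $\Phi=\Phi_n$ in (3.2), and put $h=\|H(t)\|_{q_2}$. Since $q_2>\max(d,2)$, the Hölder and Gagliardo–Nirenberg inequalities give
$$
\int\gamma\Phi_n''H^2\le C_p\int\gamma(1+v^2)H^2\le Ch^2+Ch^2Z^{1-d/q_2}(Z+D)^{d/q_2}.
$$
Because $2q_2/(q_2-d)<q_1$, Young's inequality yields
$$
dZ\le C(1+h^{q_1})(1+Z)\,dt+dN.
$$
Thus $(1+Z)\exp\big(-C\int_0^t(1+h^{q_1})\,ds\big)$ is a supermartingale. The exponential factor is bounded below by a constant, and we conclude by letting $n\to\infty$. $\square$

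### 3.2 Spreading of positivity

**Lemma 3.3.** *For $\mu,\delta\in(0,1)$ there is $\theta=\theta(\mu,\delta,d,\lambda,\Lambda)\in(0,1/2)$ with the following property. If $z$ is a free solution on $[0,t_1]$, $t_1\le1$, with $0\le z\le1$ and $\gamma\{z(0)\ge1/2\}\ge\mu$, then*
$$
\mathbb E_0\int_0^{t_1}\gamma\{z(t)<\theta\}\,dt\le\delta.
$$

*Proof.* Put
$$
L=\log(1/\theta),\qquad w=-\log(z+\theta),\qquad m=\int\gamma w,\qquad e=\int\gamma|\nabla w|^2.
$$
The function $\Phi(s)=-\log(s+\theta)$ satisfies $\Phi''=(\Phi')^2$ on $[0,1]$. Hence (3.1) gives
$$
dm\le\big(C-\tfrac\lambda2e\big)dt+dN,\qquad d\langle N\rangle\le\Lambda^2e\,dt.
$$
Also $m(0)\le(1-\mu)L+\log2$ and $m\ge-\log2$.

By the exponential martingale inequality, outside an event of conditional probability at most $\exp(-\lambda\mu L/(4\Lambda^2))$,
$$
N_t\le\frac\lambda{4\Lambda^2}\langle N\rangle_t+\frac{\mu L}2\qquad\text{for all }t.
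$$
Outside this event,
$$
m(t)+\frac\lambda4\int_0^te\,ds\le\Big(1-\frac\mu2\Big)L+C.
$$
For large $L$ this has two consequences. First, $\int_0^{t_1}e\,ds\le CL$. Second, $w-m\ge\mu L/4$ wherever $z<\theta$. Poincaré's inequality then gives
$$
\int_0^{t_1}\gamma\{z<\theta\}\,dt\le\frac C{\mu^2L}.
$$
It remains to choose $L$ large. $\square$

## 4 Proof of the first main result

*Proof of Theorem 2.1.* We may assume that $\|G\|_\infty\le1$. By (2.1) and Lemma 3.1(b), $|y(t)|\le1$. By (2.1) and uniqueness for (1.2),
$$
\langle y(t),\eta\rangle=\mathbb E_t\langle y(s),u(s)\rangle,\qquad t\le s\le T,\tag{4.1}
$$
where $u$ is the free solution with $u(t)=\eta\in L^2$. We divide the rest of the proof into three steps. In the first two we work at unit scale and write $\mathbb E$ for $\mathbb E_0$.

**Step 1.** In this step, we control the mass of a test solution.

Let $u$ be the free solution with $u(0)=|B_\ell|^{-1}1_{B_\ell}$, where $0<\ell\le1$, and put $M(t)=\int u(t)$. We claim that there is $\varepsilon_0=\varepsilon_0(d,\lambda,\Lambda)>0$ such that $\Sigma(4)\le\varepsilon_0$ implies
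$$
\mathbb E|M(t)-1|^2\le C\Sigma(4)^2,\qquad\mathbb E\int(1+|x|^2)^{d+2}u(t)^2\le C\qquad(\tfrac12\le t\le1),\tag{4.2}
$$
uniformly in $\ell$.

The energy estimate with truncated weights shows that $u$ and $\nabla u$ are square integrable against every polynomial weight. Testing (1.2) with cutoff functions tending to $1$, we find that $M$ is a square integrable martingale and
$$
dM=\Big(\int\sigma^k\cdot\nabla u\,dx\Big)dW^k.\tag{4.3}
$$
Put $s=t+\ell^2$, $b=1+|x|^2/s$, $\psi=b^{d+2}$, and
$$
P=s^{d/2}\,\mathbb E\int\psi u^2,\qquad Q=s^{d/2+1}\,\mathbb E\int\psi|\nabla u|^2,\qquad S=\mathbb EM(1)^2\ge1.
$$
We have $|\nabla\psi|^2\le C\psi^2/(sb)$ and $s\,\partial_t\psi=-(d+2)\psi(1-1/b)$. The energy identity therefore gives
$$
sP'\le-\lambda Q-2P+Cs^{d/2}\,\mathbb E\int\frac\psi b\,u^2.
$$
The region where $b\ge C$ contributes at most $P$ to the last term. On the remaining region $\psi$ is bounded, and we use Nash's inequality in the form
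$$
s^{d/2}\int u^2\le\delta s^{d/2+1}\int|\nabla u|^2+C_\delta M^2.
$$
For small $\delta$ this yields
$$
sP'\le-\tfrac\lambda2Q-P+CS\qquad(0\le t\le1).\tag{4.4}
$$
Since $P(0)\le C$, we obtain $P\le CS$. Integrating (4.4) then gives $\int Q\,ds/s\le CS$ over each range $2^{-i}\le\sqrt s\le2^{1-i}$, $i\ge0$, intersected with $0\le t\le1$.

On the other hand, (4.3), (AS2) with $r=\sqrt s$, and the Cauchy–Schwarz inequality give
$$
\frac d{dt}\mathbb EM^2\le\varpi(\sqrt s)^2\,\mathbb E\Big(\int\Big(1+\frac{|x|}{\sqrt s}\Big)|\nabla u|\Big)^2\le C\varpi(\sqrt s)^2\,\frac Qs.
$$
Summing over the dyadic ranges,
$$
S-1\le CS\sum_{i\ge0}\varpi(2^{1-i})^2\le CS\,\Sigma(4)^2.
$$
For small $\varepsilon_0$ this gives $S\le2$, and (4.2) follows.

**Step 2.** In this step, we show that two test solutions overlap.

Let $u_1,u_2$ start from the normalized indicators of $B_\ell(x_1)$ and $B_\ell(x_2)$, where $x_1=0$ and $|x_2|\le1$. Let $M_1,M_2$ be their masses. After decreasing $\varepsilon_0$, we claim that there is $\theta_0=\theta_0(d,\lambda,\Lambda)>0$ such that
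$$
\begin{gathered}
\mathbb E\|u_1(1)-u_2(1)\|_1\le2(1-\theta_0),\\
\mathbb E\int|x|\,u_i(1)\le C,\qquad\mathbb E|M_1(1)-M_2(1)|\le C\Sigma(4).
\end{gathered}\tag{4.5}
$$
The last two bounds follow from (4.2).

By (4.2) and Chebyshev's inequality, there is $L=L(d,\lambda,\Lambda)$ such that, with probability at least $7/8$,
$$
M_i(\tfrac12)\ge\tfrac12,\qquad\int(1+|x|^2)^{d+2}u_i(\tfrac12)^2\le L.
$$
Choose $R_1$ so that, on this event, the mass of $u_i(1/2)$ outside $B_{R_1}$ is at most $1/8$. Put $h=(8|B_{R_1}|)^{-1}$. The set $B_{R_1}\cap\{u_i(1/2)\ge h\}$ then carries mass at least $1/4$, so its Lebesgue measure is at least $1/(16L)$. Its $\gamma$-measure is therefore at least some $\mu=\mu(d,\lambda,\Lambda)>0$.

On this event, apply Lemma 3.3 with $\delta=1/32$ to the free solution $z_i$ with $z_i(1/2)=\min\{u_i(1/2)/h,1\}$. By comparison, $u_i\ge hz_i$.

Equip $\Omega\times(1/2,1)\times\mathbb R^d$ with the probability measure $\mathbb P\otimes2\,dt\otimes\gamma\,dx$. The set $\{u_i<h\theta\}$ has measure at most $1/8+1/16$. Hence $\min(u_1,u_2)\ge h\theta$ on a set of measure at least $1/2$. Since $\gamma$ is bounded, there is $\theta_0>0$ such that
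$$
\int_{1/2}^1\mathbb E\int\min(u_1,u_2)\,dx\,2\,dt\ge\theta_0.
$$
Now $\mathbb E\|u_1-u_2\|_1=2-2\,\mathbb E\int\min(u_1,u_2)$, and this quantity is nonincreasing in time by Lemma 3.1(b). This proves (4.5).

**Step 3.** In this step, we transpose (4.5) and iterate.

Let $O(t,r)$ be the essential supremum of $|y(t,x)-y(t,x')|$ over all $(\omega,x,x')$ with $|x-x'|<r$. Suppose that $t'=t+r^2\le T$ and $\Sigma(4r)\le\varepsilon_0$. Fix $R\ge2$, and put $O'=O(t',2Rr)$.

Take $|x_1-x_2|<r$. Let $c$ be the midpoint of the essential range of $y(t',\cdot)$ on $B_{Rr}(x_1)$. It is $\mathcal F_{t'}$-measurable, and $|c|\le1$. Chaining along segments gives, almost everywhere,
$$
|y(t',x)-c|\le\frac{O'}2+2O'\,\frac{|x-x_1|}{Rr}.
$$
Let $\eta_i$ be the normalized indicator of $B_\ell(x_i)$, with $\ell\le r$, and let $u_i$ start from $\eta_i$ at time $t$. By (4.1),
$$
\langle y(t),\eta_1-\eta_2\rangle=\mathbb E_t\Big[\langle y(t')-c,\,u_1(t')-u_2(t')\rangle+c\big(M_1(t')-M_2(t')\big)\Big].
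$$
The rescaled form of (4.5) now gives
$$
|\langle y(t),\eta_1-\eta_2\rangle|\le\Big(1-\theta_0+\frac CR\Big)O'+C\Sigma(4r).
$$
This holds simultaneously for rational centers and radii, and hence for all of them. Let $\ell\to0$ at Lebesgue points, and fix $R$ with $C/R\le\theta_0/2$. We obtain
$$
O(t,r)\le\Big(1-\frac{\theta_0}2\Big)O(t+r^2,2Rr)+C\Sigma(4r).\tag{4.6}
$$

Let $\rho^2\le T-t$. If $\Sigma(\rho)>\varepsilon_0$, then (2.2) follows from $|y|\le1$. Otherwise, put $r_j=(2R)^{-j}\rho$, and apply (4.6) successively with $r=r_n,r_{n-1},\dots,r_1$. This is permitted because $\sum_{j\ge1}r_j^2\le\rho^2$ and $4r_1\le\rho$. The result is
$$
O(t,r_n)\le2(1-\theta_0/2)^n+C\Sigma(\rho).
$$
Defining $\alpha$ by $(2R)^{-\alpha}=1-\theta_0/2$, we get (2.2) for almost every $(x,x')$. Since $\Sigma(\rho)\to0$ as $\rho\to0$, the mollifications of $y(t,\cdot)$ are equicontinuous. Their limit is the required version. $\square$

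## 5 Proof of the second main result

*Proof of Theorem 2.2.* We take $\sigma=0$ up to time $t_0$ and shift time so that $t_0=0$. Write $x^1$ for the first coordinate, and put
$$
\sigma(t,x)=\varpi(\sqrt t)\tanh\big(x^1/\sqrt t\big)\,e_1,\qquad h(t)=\frac{\varpi(\sqrt t)}{\sqrt t}.
$$
Then (AS1) holds with $\lambda=1/2$. Since $\varpi$ is nondecreasing and $\varpi(r)/r$ is nonincreasing,
$$
|\sigma(t,x)-\sigma(t,x')|\le\varpi(\sqrt t)\min\big\{2,\,|x-x'|/\sqrt t\big\}\le2\varpi(|x-x'|).
$$

**Step 1.** In this step, we show that the masses of the test solutions are not uniformly integrable.

Let $\eta_n$ be the normalized indicator of $B_{1/n}$, with $n^{-2}<T$. Let $u_n$ be the free solution starting from $\eta_n$, and let $M_n$ be its mass. The derivation of (4.3) did not use (AS2). Integrating by parts in (4.3), we get
$$
dM_n=-h\,\kappa_nM_n\,dW,\qquad\kappa_n(t)=\frac1{M_n(t)}\int\tanh'\big(x^1/\sqrt t\big)\,u_n(t)\,dx\in[0,1],
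$$
where $\kappa_n=0$ if $M_n=0$.

Define a probability measure by $d\mathbb Q_n=M_n(T)\,d\mathbb P$. By Girsanov's theorem, $\widetilde W=W+\int_0^\cdot h\kappa_n\,dt$ is a $\mathbb Q_n$-Brownian motion. Taking expectations in (1.2) gives $\mathbb Eu_n(t)=e^{t\Delta}\eta_n$. Consequently there is an absolute constant $c_0>0$ such that
$$
\mathbb E^{\mathbb Q_n}\kappa_n(t)=\int\tanh'\big(x^1/\sqrt t\big)\,e^{t\Delta}\eta_n\,dx\ge c_0\qquad(t\ge n^{-2}).
$$

By hypothesis, $A_n:=\int_{n^{-2}}^Th^2\,dt\to\infty$. Consider
$$
I_n:=-\frac1{A_n}\int_{n^{-2}}^Th\,dW=-\frac1{A_n}\int_{n^{-2}}^Th\,d\widetilde W+\frac1{A_n}\int_{n^{-2}}^Th^2\kappa_n\,dt.
$$
Under $\mathbb P$, the variable $I_n$ is centered, with variance $1/A_n$. Under $\mathbb Q_n$, the same is true of the first term on the right. The last term lies in $[0,1]$ and has $\mathbb Q_n$-mean at least $c_0$. It is therefore at least $c_0/2$ with $\mathbb Q_n$-probability at least $c_0/2$. For $\Gamma_n=\{I_n\ge c_0/4\}$ we conclude that
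$$
\mathbb P(\Gamma_n)\to0,\qquad\liminf_{n\to\infty}\mathbb E\big[1_{\Gamma_n}M_n(T)\big]\ge\frac{c_0}2.\tag{5.1}
$$

**Step 2.** In this step, we choose the terminal datum.

Take $\chi\in C_c^\infty$ with $0\le\chi\le1$ and $\int(1-\chi)\,e^{T\Delta}\eta_n\le c_0/4$ for all $n$. Put $X_n=\langle\chi,u_n(T)\rangle$. By (5.1),
$$
\liminf_{n\to\infty}\mathbb E[1_{\Gamma_n}X_n]\ge\frac{c_0}4,\qquad\text{although }\mathbb P(\Gamma_n)\to0.
$$
The Vitali–Hahn–Saks theorem states that finite measures which are absolutely continuous with respect to $\mathbb P$, and converge on every event, are uniformly absolutely continuous. Hence there is $\Gamma\in\mathcal F_T$ for which $\mathbb E[1_\Gamma X_n]$ does not converge.

For $G=1_\Gamma\chi$, the transposition identity (2.1) reads
$$
\mathbb E\langle y(0),\eta_n\rangle=\mathbb E[1_\Gamma X_n].
$$
Since $|y(0)|\le1$, dominated convergence shows that the averages $\langle y(0),\eta_n\rangle$ fail to converge with positive probability. On this event, no version of $y(0,\cdot)$ is continuous at the origin. $\square$

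## 6 Proof of the third main result

The oscillation of $u$ over a cylinder is not known at the initial time of the cylinder, which obstructs the classical iteration. We iterate weighted norms at fixed times instead. For large $p$, the gain per scale can be made to exceed the growth in the number of cylinders.

*Proof of Theorem 2.3.* By linearity we may assume that $K=1$. Steps 2 and 3 treat case (i).

**Step 1.** In this step, we prove the following contraction property.

*For every $\kappa>0$ there is $p_1=p_1(\kappa,d,\lambda,\Lambda)$ such that, for $p\ge p_1$ and every free solution $z$ on $[0,1]$ with $\int\gamma|z(0)|^p<\infty$, there is an $\mathcal F_0$-measurable $c$ satisfying*
$$
\mathbb E_0\int\gamma_{1/2}|z(1)-c|^p\le\kappa\int\gamma|z(0)|^p.\tag{6.1}
$$

There is nothing to prove where $z(0)=0$. After multiplying by an $\mathcal F_0$-measurable factor, we may therefore assume that
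$$
\int\gamma|z(0)|^p=1,\qquad\gamma\{z(0)\le0\}\ge\tfrac12.
$$
For $S\subset\Omega\times(0,1)\times\mathbb R^d$, write $\nu(S)=\mathbb E_0\int_0^1\int\gamma1_S$. Let $k\ge1$ and $\delta\in(0,1/2)$ be parameters. Take $\theta$ from Lemma 3.3 with $\mu=1/2$, and put $b=1+\theta/2$.

Split $z=z'+z''$ into free solutions, where $z'(0)$ is the truncation of $z(0)$ to $[-b,b]$. Then $|z'|\le b$. Lemma 3.3, applied to $(b-z')/(2b)$, gives
$$
\nu\{z'>b-2\theta\}\le\delta.
$$
Next, $|z''(0)|^2\le b^{2-p}|z(0)|^p$. By Lemma 3.1(c) with exponent $2$,
$$
\nu\{|z''|>\theta/2\}\le C\theta^{-2}b^{2-p}\le\delta
$$
once $p$ is large in terms of $\theta$ and $\delta$. Hence, outside a set $S$ with $\nu(S)\le2\delta$,
$$
-2\le z\le1-\theta.
$$

Take $c=-k/p$, with $p\ge2k/\theta$. Outside $S$ there are two cases. If $z\ge c$, then $0\le z-c\le1-\theta/2$. If $z<c$, then $|z-c|\le|z|\,(1-k/(2p))$. On $S$ we use $|z-c|\le(1+k/p)\max(1,|z|)$. Altogether,
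$$
|z-c|^p\le(1-\theta/2)^p+e^{-k/2}|z|^p+e^k(1+|z|^p)1_S.\tag{6.2}
$$
Since $\gamma_{1/2}\le C\gamma^2$, Hölder's inequality with respect to $\nu$ and Lemma 3.1(d) give
$$
\mathbb E_0\int_0^1\!\!\int\gamma_{1/2}(1+|z|^p)1_S\le C\nu(S)^{\varepsilon/(1+\varepsilon)}.
$$
Apply Lemma 3.1(c), with $r=1/2$, to $z-c$ on $[t,1]$, and average over $t\in(0,1)$. Together with (6.2), this yields
$$
\mathbb E_0\int\gamma_{1/2}|z(1)-c|^p\le C\Big[(1-\theta/2)^p+e^{-k/2}+e^k\delta^{\varepsilon/(1+\varepsilon)}\Big].
$$
Here $C$ and $\varepsilon$ depend only on $d,\lambda,\Lambda$. Choose first $k$ large, then $\delta$ small, which fixes $\theta$, and finally $p_1$ large. This proves (6.1).

**Step 2.** In this step, we iterate (6.1).

Take $\kappa=2^{-(d+4)}$ and $p_0=\max\{p_1,\,2(d+4)/\beta\}$. Fix $p\ge p_0$ and $(t_*,x_*)\in[\tau,T]\times\overline B_1$. Put
$$
r_j=2^{-j}\min\{1,\sqrt\tau/2\},\qquad s_j=t_*-\tfrac43r_j^2,
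$$
so that $s_0>0$ and $s_{j+1}-s_j=r_j^2$. For a random function $v$, write
$$
\|v\|_{(j)}^p=\mathbb E\int\gamma_{r_j}(x-x_*)\,|v|^p\,dx.
$$
We construct $\mathcal F_{s_j}$-measurable constants $c_j$, starting with $c_0=0$, and put $A_j=\|u(s_j)-c_j\|_{(j)}$. The maximum principle and Lemma 3.2 give
$$
\sup_{t\le T}\|u(t)\|_{(0)}\le C.\tag{6.3}
$$

On $[s_j,t_*]$, write $u-c_j=z_j+w_j$, where $z_j$ is free and $w_j(s_j)=0$. Rescaling by $r_j$ multiplies the norm of $H$ by at most $r_j^\beta$. Lemma 3.2 therefore gives
$$
\|w_j(t)\|_{(j)}\le Cr_j^\beta\qquad(s_j\le t\le t_*).\tag{6.4}
$$
Let $c$ be given by the rescaled form of (6.1) for $z_j$, and set $c_{j+1}=c_j+c$. Since $\gamma_{r/2}\le C\gamma_r$,
$$
A_{j+1}\le2^{-(d+4)/p}A_j+Cr_j^\beta.
$$
As $\beta>(d+4)/p$, it follows that $A_j\le Cr_j^{(d+4)/p}$.

By Lemma 3.1(c) and (6.4), the same bound holds for $\|u(t)-c_j\|_{(j)}$, for all $t\in[s_j,t_*]$. Let $Q=(t_*-r_j^2,t_*)\times B_{r_j}(x_*)$, and let $u_Q$ be the mean of $u$ over $Q$. Then
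$$
\mathbb E\,\frac1{|Q|}\iint_Q|u-u_Q|^p\le Cr_j^{d+4}.\tag{6.5}
$$

**Step 3.** In this step, we pass to pathwise continuity.

For each $j$, choose a family $\mathcal Q_j$ of at most $Cr_j^{-d-2}$ such cylinders. We require that every parabolic ball of radius $r_j/4$ centered in $[\tau,T]\times\overline B_1$, intersected with $\{t<T\}$, lies in one of them. By (6.5), the random variable
$$
\Xi=\sum_{j\ge0}\sum_{Q\in\mathcal Q_j}\frac1{r_j|Q|}\iint_Q|u-u_Q|^p
$$
satisfies $\mathbb E\,\Xi\le C\sum_jr_j\le C$.

Thus, almost surely, the mean $p$-th power oscillation of $u$ over each small parabolic ball of radius $r$ is at most $C\Xi r$. By the parabolic form of Campanato's theorem [3], $u$ has a representative that is Hölder continuous of order $1/p$ in the parabolic metric, with seminorm at most $C\Xi^{1/p}$. This representative agrees with $u(t)$ for every $t$, because $u$ is continuous in $L^2$. Together with (6.3), this proves (2.3) in case (i).

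**Step 4.** In this step, we treat case (ii).

Extend the coefficients outside $B_4$ by $a=\lambda I$ and $\sigma=0$. Let $\zeta\in C_c^\infty(B_4)$ satisfy $0\le\zeta\le1$ and $\zeta=1$ on $B_3$. Then $\tilde u=\zeta u$ solves (1.2) on $\mathbb R^d$ with the sources
$$
\tilde F=\zeta F-u\,a\nabla\zeta,\qquad\tilde g=\zeta g-u\,\sigma\cdot\nabla\zeta,\qquad\tilde f=\zeta f-F\cdot\nabla\zeta,
$$
and the additional drift $f_1=-a\nabla u\cdot\nabla\zeta$. The first three have norm at most $C$ in $L^{q_1}(0,T;L^{q_2})$. The function $f_1$ vanishes on $B_3$, and the local energy estimate gives $\mathbb E\int_0^T\int|f_1|^2\le C$.

Repeat Step 2 for $\tilde u$, for which (6.3) is trivial. Now $\tilde u-c_j=z_j+w_j+w_j'$, where $w_j'$ is generated by $f_1$ alone. By (3.2) with $\Phi(s)=s^2$, rescaled,
$$
\mathbb E\int\gamma_{r_j}(x-x_*)\,|w_j'(t)|^2\le Cr_j^{2-d}e^{-2/r_j}.
$$
On the other hand, $|\tilde u|\le1$, and $|z_j+c_j|\le1$ by the maximum principle. Lemma 3.2 for $w_j$, with exponent $2p-2$, then gives
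$$
\mathbb E\int\gamma_{r_j}(x-x_*)\,|w_j'(t)|^{2p-2}\le C.
$$
By the Cauchy–Schwarz inequality, $w_j'$ also satisfies (6.4). The rest of Steps 2 and 3 applies without change, and $\tilde u=u$ on $B_3$. $\square$

## 7 Some examples

### 7.1 Passive scalars in rough incompressible flows

Let $\kappa>0$, and let $\sigma^k$ be deterministic divergence free fields with $\sum_k|\sigma^k|^2$ bounded. The Stratonovich equation
$$
du=\kappa\Delta u\,dt+\sigma^k\cdot\nabla u\circ dW^k
$$
has the Itô form (1.2), with $a=\kappa I+\frac12\sum_k\sigma^k\otimes\sigma^k$. Assumption (AS1) holds with $\lambda=\kappa$, and (AS2) holds with $\varpi=0$. For bounded data, the scalar is therefore Hölder continuous in time and space, and the adjoint state is Hölder continuous in space. The velocity need not be continuous or generate a flow.

### 7.2 Quasilinear equations

Consider
$$
du=\operatorname{div}\big(A(x,u,\nabla u)\nabla u\big)dt+B^k(x,u)\cdot\nabla u\,dW^k,
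$$
where $A$ and $B$ are Borel functions satisfying the inequalities of (AS1). Any variational solution solves (1.2) with $a=A(x,u,\nabla u)$ and $\sigma=B(x,u)$. If its initial value is bounded, Theorem 2.3 shows that it is almost surely Hölder continuous for positive times.

### 7.3 An optimal control problem

Assume that the filtration is generated by the $W^k$. In (1.2), take $F=0$ and $g=0$, regard $f$ as a control, and minimize
$$
\mathbb E\Big[\langle G,u(T)\rangle+\frac12\int_0^T\|f\|_2^2\,dt\Big].
$$
By Itô's formula for $\langle y,u\rangle$, the cost equals a constant plus $\mathbb E\int_0^T\big(\langle y,f\rangle+\frac12\|f\|_2^2\big)dt$. The optimal control is thus $f=-y$. For bounded $G$, it is continuous in space at every time $t<T$ under (AS2). By Theorem 2.2, continuity of $\sigma$ alone does not guarantee this.
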